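\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}
\newcommand{\Sm}{\mathfrak S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Parabolic optimal transport]{Parabolic optimal transport on manifolds without the stay-away property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic optimal transport equation for the squared distance on a closed Riemannian $n$-manifold. Kim, Streets and Warren proved convergence assuming the strong MTW condition and the stay-away property. We show that the weak MTW condition is necessary and sufficient for long time existence together with exponential convergence, provided a certain degenerate kind of conjugate cut point, of multiplicity at least $\max\{2,n/2\}$, does not occur. That the flow stays away from the cut locus is part of the conclusion. The result covers all surfaces, all nonfocal manifolds, products of round spheres, and nearly round spheres with arbitrary smooth positive densities.
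\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, let $c=d^2/2$, and let $\rho,\bar\rho$ be smooth positive probability densities with respect to volume. The optimal map from $\rho$ to $\bar\rho$ has the form $T(x)=\exp_x\nabla u(x)$ \cite{Mc}. This paper concerns a parabolic equation that produces the potential $u$. Put
\[
\G=\{(x,p)\in TM: d(x,\exp_xp)=|p|\},\qquad
\I=\{(x,p):(x,sp)\in\G\text{ for some }s>1\}.
\]
The set $\G$ is compact. Its open dense subset $\I$ consists of the vectors that are nonconjugate and are the only minimizing velocity between their endpoints. For $(x,p)\in\I$ the cost is smooth near $(x,\exp_xp)$, and we let $A(x,p)$ be its Hessian in $x$. A function $u\in C^2(M)$ is \emph{admissible}, or locally strictly $c$-convex, if at every point
\[
(x,\nabla u)\in\I\qquad\text{and}\qquad w:=\nabla^2u+A(x,\nabla u)>0 .
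\]
For example, $u\equiv0$ is admissible. The equation is
\begin{equation}\label{flow}
u_t=\theta:=\ln\det w+\ln\det (d_{\nabla u}\exp_x)-\ln\rho(x)+\ln\bar\rho(T(x)).
\end{equation}

Up to a positive factor, the curvature of Ma, Trudinger and Wang \cite{MTW} is $\Sm(\xi,\eta)=-\partial_\eta^2A(x,p)(\xi,\xi)$, where $\partial_\eta$ differentiates in $p$. The \emph{weak $\mathsf{MTW}$ condition} is
\begin{equation}\label{wmtw}
\Sm(\xi,\eta)\ge0\qquad\text{whenever }(x,p)\in\I\text{ and }\langle\xi,\eta\rangle=0 .
\end{equation}

Kim, Streets and Warren \cite{KSW} proved, for general costs, that \eqref{flow} has a global solution which converges exponentially, under two hypotheses. One is the strong $\mathsf{MTW}$ condition, a strict form of \eqref{wmtw}. The other is the \emph{stay-away property}: two-sided bounds on $\det DT$ must keep the graph of $T$ at a definite distance from the singularities of $c$. The first hypothesis excludes products of spheres, a case left open in \cite{KSW}. Because of the second, their result on perturbed spheres restricts the data in terms of the size of the perturbation (see \cite{DG}).

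On Euclidean domains, where the cost is smooth, Kitagawa \cite{Kt} proved convergence under the weak condition. Abedin and Kitagawa obtained an exponential rate \cite{AK1} and a perturbative result for other costs \cite{AK2}. Berman \cite{Be} related the flow to the Sinkhorn algorithm. Recently Bhattacharya, Warren and Weser \cite{BWW} extended \cite{KSW} to immersed Lagrangians, assuming strict positivity of the curvature and that the flow remains away from the cut locus. For the stationary problem, the preprints \cite{O1,O2} show that \eqref{wmtw} alone gives convex injectivity domains and H\"older continuous optimal maps. They do not give smoothness or separation from the cut locus.

The difficulty lies at conjugate cut points, where $A$ is unbounded. To state our result we use the inequality
\begin{equation}\label{U}
\Sm(\xi,\eta)\ge-C\,|\langle\xi,\eta\rangle|\,|\tilde\xi|\,|\eta|\quad\text{for all }\xi,\eta,\qquad\text{where }\xi=(d_p\exp_x)^*\tilde\xi .
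\end{equation}
Since $|\xi|\le C|\tilde\xi|$, it follows from the condition $\mathsf{MTW}(0,C)$ of \cite{LV}, which has $|\xi|$ in place of $|\tilde\xi|$. We call $(x,p)\in\G$ \emph{exceptional} if all three of the following hold:
\begin{itemize}
\item[(a)] its multiplicity $\dim\ker d_p\exp_x$ is at least $\max\{2,n/2\}$;
\item[(b)] $p$ is the only minimizing velocity from $x$ to $\exp_xp$;
\item[(c)] there are no neighborhood $\mathcal N$ of $(x,p)$ and constant $C$ for which \eqref{U} holds on $\mathcal N\cap\I$.
\end{itemize}

\begin{theorem}[Parabolic flow under the weak $\mathsf{MTW}$ condition]\label{main}
Suppose that $(M,g)$ has no exceptional vector. Then the following are equivalent.
\begin{itemize}
\item[(i)] The weak $\mathsf{MTW}$ condition holds.
\item[(ii)] For all smooth positive probability densities $\rho,\bar\rho$ and every admissible $u_0\in C^2(M)$, equation \eqref{flow} has a unique solution
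\[
u\in C^0(M\times[0,\infty))\cap C^\infty(M\times(0,\infty))
\]
that is admissible for $t>0$ and has $u(\cdot,0)=u_0$. The points $(x,\nabla u(x,t))$ remain in a fixed compact subset of $\I$. As $t\to\infty$, $u(\cdot,t)$ converges exponentially in every $C^m(M)$ to an admissible function $u_\infty$, and $\exp\nabla u_\infty$ is the optimal map from $\rho$ to $\bar\rho$.
\end{itemize}
The implication \textup{(ii)}$\Rightarrow$\textup{(i)} holds on every closed connected manifold.
\end{theorem}

\begin{corollary}\label{cor}
Conclusion \textup{(ii)} holds, with no restriction on the densities, in each of the following cases:
\begin{itemize}
\item[(1)] surfaces satisfying \eqref{wmtw};
\item[(2)] manifolds satisfying \eqref{wmtw} whose minimizing geodesics all have multiplicity less than $n/2$, in particular nonfocal ones;
\item[(3)] manifolds with $\Sm(\xi,\eta)\ge0$ for all $\xi,\eta$, which by \cite{KM} include products of round spheres and flat tori, and their images under Riemannian submersions;
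\item[(4)] smooth metrics on $S^n$ that are $C^4$-close to the round one, and their quotients by free isometric actions of finite groups.
\end{itemize}
\end{corollary}

Indeed, (a) never holds in cases (1) and (2). In cases (3) and (4), inequality \eqref{U} holds on all of $\I$, which gives \eqref{wmtw} and rules out (c). For nearly round spheres this is a consequence of the main estimate of Figalli, Rifford and Villani \cite{FRV}, and it passes to quotients by lifting geodesics.

\begin{remark}
One would like to have Theorem~\ref{main} on every closed manifold. We have not proved this. We know of no manifold satisfying \eqref{wmtw} that has an exceptional vector, but we cannot rule one out when $n\ge3$.
\end{remark}

\begin{remark}
The absence of exceptional vectors is used only in Proposition~\ref{P:graph}, whose conclusion also follows from \eqref{wmtw} and the stay-away property. So for $c=d^2/2$ our proof contains the theorem of \cite{KSW}. We do not consider other costs.
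\end{remark}

Instead of separating the flow from the cut locus and then estimating second derivatives, we prove a second derivative estimate that is uniform up to conjugate points, and deduce the separation from it. We first rewrite \eqref{flow} in terms of a matrix $S$ that is smooth across the conjugate locus. The estimate then needs a form of \eqref{wmtw} for pairs that are only nearly orthogonal (Lemma~\ref{L:key}). At multiplicity below $n/2$ we get it from \eqref{wmtw} by a dimension count. On surfaces we use a local barrier instead.

The shape of the maximum principle argument comes from \cite{MTW,TW}, and the use of a subsolution (here $u\equiv0$) as a barrier is as in \cite{JTY}. Shortening geodesics to avoid the cut locus is a device of \cite{CMS,O1,O2}. The combination of \eqref{wmtw} with the identity $Ap=p$ in Lemma~\ref{L:barrier} also appears in \cite{O1}. The H\"older estimate of \cite{O2} enters only through Lemma~\ref{L:two}, and is not needed in cases (2)--(4) of Corollary~\ref{cor}.

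Section~\ref{S:pre} contains preliminaries and Section~\ref{S:est} the estimates. Long time existence is proved in Section~\ref{S:long}, convergence in Section~\ref{S:conv}, and necessity in Section~\ref{S:nec}.

\section{Preliminaries}\label{S:pre}

We work in orthonormal frames and identify symmetric matrices with bilinear forms. A scalar added to a matrix means that multiple of the identity. Write $|v|_B^2=\langle Bv,v\rangle$. For positive definite $B_i$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big|\sum v_i\Big|^2_{(\sum B_i)^{-1}}\le\sum|v_i|^2_{B_i^{-1}} .
\end{equation}

\subsection{Ma-Trudinger-Wang curvature near conjugate points}

In a parallel frame along $s\mapsto\exp_x(sp)$, let $J(s),K(s)$ be the matrix Jacobi fields with $J(0)=K'(0)=0$ and $J'(0)=K(0)=1$. Then $d_{sp}\exp_x=J(s)/s$. Whenever $(x,sp)\in\I$ and $s>0$, we have the standard identities (see \cite[Section 3.1]{O2})
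\begin{equation}\label{jac}
H_s:=\tfrac1sA(x,sp)=J^{-1}K,\qquad\partial_sH_s=-J^{-1}J^{-T},\qquad H_sp=p/s .
\end{equation}
Since $H_{1/2}$ is continuous on $\G$, we may fix $\Lambda$ with $H_{1/2}\le\Lambda-1$ on $\G$. Then $H_s\le\Lambda-1$ on $\I$ for $\frac12\le s\le1$. Define
\[
N_s=(\Lambda J(s)-K(s))^{-1},\qquad S_s=N_sJ(s),\qquad N=N_1,\qquad S=S_1 .
\]

\begin{lemma}\label{L:S}
The matrices $N_s$ and $S_s$ are smooth on a neighborhood of $\G\times[\frac12,1]$. On $\I$ we have $S_s=(\Lambda-H_s)^{-1}$, so that $0<S_s\le1$. On $\G$,
\begin{equation}\label{dS}
\partial_sS_s=-N_sN_s^T,\qquad p\cdot\partial_pS=\Lambda S^2-S-NN^T .
\end{equation}
\end{lemma}

\begin{proof}
On $\I$ we have $\Lambda J-K=J(\Lambda-H_s)$. Since $H_s\le\Lambda-1$, we have $1+H_s^2\le C(\Lambda-H_s)^2$. Therefore
\[
C(\Lambda J-K)(\Lambda J-K)^T\ge J(1+H_s^2)J^T=JJ^T+KK^T .
\]
The right side is uniformly positive on $\G\times[\frac12,1]$, because the fundamental matrix of the Jacobi equation is invertible. By continuity, $\Lambda J-K$ is invertible on this compact set. The formulas \eqref{dS} follow on $\I$ from \eqref{jac}, from $S_sJ^{-1}=N_s$, and from $p\cdot\partial_pA=\partial_s(sH_s)|_{s=1}$. They extend to $\G$ by continuity.
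\end{proof}

In particular $\ker S=\ker d_p\exp_x$. Differentiating $S_s^{-1}=\Lambda-H_s$ twice in $p$, in a direction $b$, gives on $\I$
\begin{equation}\label{mtwS}
s\,\Sm_{(x,sp)}(S_sa,b)=2\,|(\partial_bS_s)a|^2_{S_s^{-1}}-(\partial_b^2S_s)(a,a).
\end{equation}

\subsection{$c$-convexity of potential functions}

If $p$ is a minimizing velocity from $x$ to $y$, with midpoint $z$, then $2c(\cdot,z)+2c(z,y)$ is smooth near $x$, touches $c(\cdot,y)$ from above at $x$, and has gradient $-p$ there. The next lemma adapts an argument of \cite{KSW}.

\begin{lemma}\label{L:global}
If $u$ is admissible, then $T=\exp\nabla u$ is a diffeomorphism and
\begin{equation}\label{support}
u(z)+c(z,T(x))\ge u(x)+c(x,T(x))\qquad\text{for all }x,z\in M .
\end{equation}
Moreover $e^\theta\rho$ is a probability density, and $T$ is the optimal map from $e^\theta\rho$ to $\bar\rho$.
\end{lemma}

\begin{proof}
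Since $DT=J(1)w$, the map $T$ is a covering. It is homotopic to the identity through $\exp(s\nabla u)$, so it is onto on $\pi_1$ and has one sheet. Given $y$, let $x$ minimize $u+c(\cdot,y)$. The upper support above shows that $\nabla u(x)$ is a minimizing velocity from $x$ to $y$. Hence $x=T^{-1}(y)$, which is \eqref{support}. Finally $\bar\rho(T)|\det DT|=e^\theta\rho$, and \eqref{support} implies optimality.
\end{proof}

We shall also use the following observation.
\begin{itemize}
\item[$(*)$] Let $C^1$ functions $u_j$ converge uniformly to $u$, and let a smooth function $\psi$ touch $u$ from below at $x$. Then $\nabla u_j(x_j)\to\nabla\psi(x)$ for some $x_j\to x$.
\end{itemize}
To see this, minimize $u_j-\psi+d(x,\cdot)^2$ over a small closed ball about $x$.

\subsection{The equation in regular form}

For admissible $u$, evaluate $S$ at $(x,\nabla u)$ and put
\[
U=\nabla^2u+\Lambda,\qquad Q=U^{-1},\qquad P=S-Q,\qquad\T=\tr P^{-1}.
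\]
Since $w=U-S^{-1}>0$, we have $U\ge S^{-1}\ge1$ and $0<P,Q\le1$. Also
\[
w^{-1}=Q+QP^{-1}Q,\qquad\T\ge n,\qquad\tr w^{-1}\le2\T .
\]
As $\det w\det S=\det P\det U$ and $\det J(1)=\det S/\det N$, we obtain
\begin{equation}\label{regular}
\theta=\ln\det P+\ln\det U+f(x,\nabla u).
\end{equation}
Here $f(x,p)=-\ln\det N-\ln\rho(x)+\ln\bar\rho(\exp_xp)$ is smooth near $\G$. The linearization of $\theta$ is
\begin{equation}\label{L}
Lv=w^{ij}\nabla_{ij}v+\big(\tr(P^{-1}\partial_{p_k}S)+\partial_{p_k}f\big)\nabla_kv ,
\end{equation}
where $(w^{ij})=w^{-1}$.

\section{Estimates}\label{S:est}

In this section we assume \eqref{wmtw}. Fix an admissible $u_0\in C^2$ and a sequence of smooth admissible functions converging to it in $C^2$. A \emph{solution} will mean a smooth admissible solution of \eqref{flow} on some $M\times[0,t_1]$ that starts from a member of this sequence. Its \emph{graph} is the set of points $(x,\nabla u(x,t))$. Constants may depend on $(M,g)$, the densities and the sequence, but not on $t_1$ or on the solution. We have $|\nabla u|\le\operatorname{diam}M$. Since $\theta_t=L\theta$, the maximum principle gives
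\begin{equation}\label{theta}
|u_t|=|\theta|\le C .
\end{equation}

\subsection{The curvature of nearly orthogonal pairs}

\begin{lemma}\label{L:key}
Let $\zeta_0\in\G$ have multiplicity $k$. Suppose that $k<n/2$, or that \eqref{U} holds near $\zeta_0$. Then there is a constant $C$ such that, at all points of $\I$ near $\zeta_0$,
\begin{equation}\label{R}
(\partial_b^2S)(a,a)\le2\,|(\partial_bS)a|^2_{(S+\delta)^{-1}}+C\delta
\end{equation}
for every $\delta>0$ and all unit vectors $a,b$ with $|S(a,b)|\le\delta$.
\end{lemma}

\begin{proof}
The left side is bounded, so we may assume that $\delta$ is small. By \eqref{dS} there is a constant $\kappa$ such that $S^\tau:=S_{1-\kappa\tau}$ satisfies
\begin{equation}\label{shift}
S^\tau\ge S+2\tau\qquad\text{for }0\le\tau\le1/(2\kappa).
\end{equation}
The $p$-derivatives of $S^\tau$ of order at most two differ from those of $S$ by $O(\tau)$.

Suppose first that \eqref{U} holds near $\zeta_0$. Apply it at $(x,sp)$, where $s=1-\kappa\delta$, with $\xi=S_sa$ and $\eta=b$. Here $\tilde\xi=sN_s^Ta$ is bounded and $\langle\xi,\eta\rangle=O(\delta)$. By \eqref{mtwS} and \eqref{shift},
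\[
(\partial_b^2S)(a,a)\le2\,|(\partial_bS)a+O(\delta)|^2_{(S+2\delta)^{-1}}+C\delta ,
\]
and \eqref{R} follows from \eqref{CS}.

Now suppose that $k<n/2$. We shall write $(a,b)$ as a convex combination of two pairs to which \eqref{wmtw} applies, without changing the singular part of $(\partial_bS)a$ to first order. At the point under consideration, let $E$ be spanned by eigenvectors of $S$ for its $k$ smallest eigenvalues. Let $\Pi$ and $\Pi^\perp$ be the orthogonal projections onto $E$ and $E^\perp$. Near $\zeta_0$ we have $S\ge c_0>0$ on $E^\perp$. Choose $\epsilon=\pm1$ with $\epsilon S^\delta(a,b)\le0$. Since $\dim E^\perp>\dim E$, there is a unit vector $e\in E^\perp$ with
\[
\Pi\big((\partial_bS)e+\epsilon(\partial_eS)a\big)=0 .
\]
Put $a_r=a+re$ and $b_r=b+\epsilon re$. Then
\begin{equation}\label{frozen}
\Pi(\partial_{b_r}S)a_r=\Pi(\partial_bS)a+O(r^2).
\end{equation}

Fix $R$ with $c_0R^2/2>2R+1$. For a small constant $\nu>0$ and $|r|\le R$, let
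\[
\tau(r)=\delta+\nu r^2,\qquad X(r)=\epsilon\,S^{\tau(r)}(a_r,b_r).
\]
Then $-\min\{1,C\delta\}\le X(0)\le0$ and $|X'(0)|\le2$. Also $X''=2S^{\tau(r)}(e,e)+O(\nu)$, so we can fix $\nu$ such that $X''\ge c_0$ on $[-R,R]$. It follows that $X$ has zeros $r_-\le0\le r_+$ in $[-R,R]$ with
\begin{equation}\label{roots}
|r_+r_-|\le2|X(0)|/c_0\le C\delta .
\end{equation}
If $X(0)=0$ we take $r_\pm=0$.

Consider the function
\[
\Psi(r)=2\,\big|\Pi(\partial_bS)a+\Pi^\perp(\partial_{b_r}S)a_r\big|^2_{(S+\delta)^{-1}}-(\partial^2_{b_r}S)(a_r,a_r).
\]
We must show that $\Psi(0)\ge-C\delta$. The projection $\Pi$ commutes with $S$, and $S\ge c_0$ on $E^\perp$. Hence $|\Psi''|\le C$ on $[-R,R]$.

Let $r=r_\pm$ and $\tau=\tau(r)$. Then $S^\tau a_r$ is orthogonal to $b_r$, so \eqref{wmtw} and \eqref{mtwS} give
\[
(\partial^2_{b_r}S^\tau)(a_r,a_r)\le2\,|(\partial_{b_r}S^\tau)a_r|^2_{(S^\tau)^{-1}} .
\]
By \eqref{frozen} and $r^2\le\tau/\nu$, the vector $(\partial_{b_r}S^\tau)a_r$ differs by $O(\tau)$ from the vector in the definition of $\Psi(r)$. Moreover $S^\tau\ge(S+\delta)+\tau$. So \eqref{CS} yields $\Psi(r_\pm)\ge-C(\delta+r_\pm^2)$.

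Choose $\omega_\pm\ge0$ with $\sum\omega_\pm=1$ and $\sum\omega_\pm r_\pm=0$. Then $\sum\omega_\pm r_\pm^2=|r_+r_-|$, and by \eqref{roots},
\[
\Psi(0)\ge\sum\omega_\pm\Psi(r_\pm)-C|r_+r_-|\ge-C\delta .\qedhere
\]
\end{proof}

\subsection{Stay away from some of the singularities}

Two kinds of nonexceptional vectors are not covered by Lemma~\ref{L:key}. We show that the flow does not approach them. For the first kind we use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{O2}}]\label{T:holder}
Assume \eqref{wmtw} and let $0<\lambda_1\le\lambda_2$. There are $\alpha>0$ and $C$ such that the optimal map between any two probability densities with values in $[\lambda_1,\lambda_2]$ has a representative satisfying $d(T(x),T(x'))\le Cd(x,x')^\alpha$.
\end{theorem}

\begin{lemma}\label{L:two}
Let $p\ne p'$ be minimizing velocities from $x$ to $y$. Then some neighborhood of $(x,p)$ meets the graph of no solution.
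\end{lemma}

\begin{proof}
Otherwise there are time slices $u_j$ of solutions and points $x_j$ such that $(x_j,\nabla u_j(x_j))\to(x,p)$. Normalize $u_j(x)=0$. By \eqref{theta}, Lemma~\ref{L:global} and Theorem~\ref{T:holder}, along a subsequence $u_j\to u$ and $T_j\to T$ uniformly, and $T(x)=y$. By \eqref{support}, $u+c(\cdot,y)$ is minimal at $x$. So $u$ is touched from below at $x$ by smooth functions with gradients $p$ and $p'$, and hence by their average. Now $(*)$ and the uniform convergence of $T_j$ give $\exp_x\frac{p+p'}2=y$. This is impossible, since $|\frac{p+p'}2|<d(x,y)$.
\end{proof}

The second kind are the conjugate vectors on a surface. For $\gamma(s)=\exp_x(sp)$ let $\iota(x,p)=(\gamma(1),-\dot\gamma(1))$. For a function $h$ on $TM$ write $\bar h=h\circ\iota$, and let $h_p$ and $h_{pp}$ denote its fiber derivatives.

\begin{lemma}\label{L:h}
Let $h$ be smooth near $\zeta_0\in\G$, with $h_{pp}<0$ at $\zeta_0$ and $\bar h_{pp}<0$ at $\iota(\zeta_0)$. There are $c_1,C>0$ such that, wherever the graph of a solution is close to $\zeta_0$,
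\[
(L-\partial_t)\,h(x,\nabla u)\le C-c_1\tr U .
\]
\end{lemma}

\begin{proof}
Fix $t$ and define $\bar u(T(x))=-u(x)-c(x,T(x))$. Then $\iota$ maps the graph of $\nabla u$ to that of $\nabla\bar u$, and $\nabla^2\bar u\ge-\Lambda$ by \eqref{support}. On the graph of $\nabla u$, the function $e^\theta$ is the ratio of the pullback of $\bar\rho\,d\mathrm{vol}$ by $y=\exp_xp$ to the pullback of $\rho\,d\mathrm{vol}$ by $x$.

Identify $TM$ with $T^*M$ and move this graph by the Hamiltonian field $\dot x=-h_p$, $\dot p=h_x$. The potential then varies by $h(x,\nabla u)$. So the derivative of $\theta$ along a trajectory is
\[
Lh-\langle h_p,\nabla\theta\rangle=(L-\partial_t)h .
\]
On the other hand, $\iota$ reverses the symplectic form, so $\dot y=\bar h_p(y,\nabla\bar u)$. Differentiating the logarithm of the ratio gives
\[
(L-\partial_t)h=\frac1\rho\operatorname{div}\big(\rho\,h_p(x,\nabla u)\big)+\frac1{\bar\rho}\operatorname{div}\big(\bar\rho\,\bar h_p(y,\nabla\bar u)\big).
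\]
The right side is $\tr(h_{pp}U)+\tr(\bar h_{pp}(\nabla^2\bar u+\Lambda))+O(1)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L:barrier}
Let $n=2$. Suppose that $\zeta_0=(x_0,p_0)\in\G$ is conjugate and is the only minimizing velocity from $x_0$ to $y_0=\exp_{x_0}p_0$. Then some neighborhood of $\zeta_0$ meets the graph of no solution.
\end{lemma}

\begin{proof}
\emph{Step 1: a nonnegative function on $\G$.} Let $\Phi(x,y,z)=2c(x,z)+2c(z,y)$, so that $\min_z\Phi=c(x,y)$. For $\zeta=(x,p)$ near $\zeta_0$ and $y=\exp_xp$, the midpoint $z(\zeta)=\exp_x(p/2)$ is a critical point of $\Phi(x,y,\cdot)$ with value $|p|^2/2$. It is a minimum point if $\zeta\in\G$. Differentiating $\Phi_z=0$ in $p$ gives
\begin{equation}\label{factor}
\Phi_{zy}\,d_p\exp_x+\tfrac12\Phi_{zz}\,d_{p/2}\exp_x=0 ,
\end{equation}
where $\Phi_{zy}$ and $d_{p/2}\exp_x$ are invertible. So at $\zeta_0$ the kernel of $\Phi_{zz}$ is a line. Take coordinates $(z^1,z^2)$ at $z(\zeta_0)$ in which $\partial_1$ spans this line at the origin. Let $\phi(x,y,v)$ be the minimum of $\Phi(x,y,(v,z^2))$ over small $z^2$. This function is smooth. Define
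\[
G(\zeta,v)=\frac2{v^2}\big[\phi(x,y,z^1(\zeta)+v)-\phi(x,y,z^1(\zeta))\big].
\]
Then $G$ is smooth, and $G\ge0$ for $\zeta\in\G$. Let $\sigma(\zeta)$ and $m(\zeta)$ be the values of $\phi_{vv}$ and $\phi_{vvv}$ at $(x,y,z^1(\zeta))$. Both vanish at $\zeta_0$, and there $\phi_{vvvv}=:6q\ge0$. Thus
\begin{equation}\label{G}
G(\zeta,v)=\sigma+\tfrac13mv+\tfrac12qv^2+O\big(v^2(|v|+|\zeta-\zeta_0|)\big).
\end{equation}
Put $h_0=\sigma$ if $q=0$, and $h_0=G(\zeta,-m/(3q))$ if $q>0$. Then $h_0\ge0$ on $\G$. In the second case $h_0=\sigma-m^2/(18q)+O(|\zeta-\zeta_0|^3)$.

\emph{Step 2: the fiber derivatives of $h_0$.} By \eqref{factor}, $\sigma$ is a smooth positive multiple of $\det S$. So \eqref{dS} gives $p\cdot\partial_p\sigma=-\beta<0$ at $\zeta_0$. Let $\eta$ span $\ker d_{p_0}\exp_{x_0}$, normalized by $dz^1(\eta)=1$. By the Gauss lemma, $\eta\perp p_0$. Let $y_s=\exp_{x_0}(p_0+s\eta)$, so that $\dot y_0=0$, and let $\dot\gamma$ be the final velocity of the geodesic $\zeta_0$.

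Differentiate the identities $\phi_v=0$ and $\phi=|p|^2/2$ twice along $p_0+s\eta$, using $\phi_y=\dot\gamma$ at $\zeta_0$. This gives $\phi_{vy}\cdot\ddot y_0=0$ and $\langle\dot\gamma,\ddot y_0\rangle=|\eta|^2$. Differentiating $\phi_v=0$ and $\phi_{vv}=\sigma$ along the ray through $p_0$ gives $\phi_{vy}\cdot\dot\gamma=0$ and $\phi_{vvy}\cdot\dot\gamma=-\beta$. Since $\phi_{vy}\ne0$ and $n=2$, we conclude that $\ddot y_0=|\eta|^2|p_0|^{-2}\dot\gamma$. With $\mu=\beta|\eta|^2|p_0|^{-2}>0$, it follows that
\begin{equation}\label{expand}
\sigma(x_0,p_0+s\eta)=(3q-\tfrac\mu2)s^2+O(s^3),\qquad m(x_0,p_0+s\eta)=6qs+O(s^2).
\end{equation}
Hence, at $\zeta_0$,
\[
p\cdot\partial_ph_0=-\beta,\qquad\partial_\eta h_0=0,\qquad\partial_\eta^2h_0=2q-\mu .
\]

\emph{Step 3: $2q<\mu$.} Suppose not, so that $q>0$. Fix $R$, and for $|r|\le R$ let $p=(1-\varepsilon^2)(p_0+\varepsilon r\eta)$. By \eqref{G} and \eqref{expand},
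\[
G((x_0,p),v)=\varepsilon^2\big(\beta+(q-\tfrac\mu2)r^2\big)+\tfrac q2(v+2\varepsilon r)^2+O\big((\varepsilon+|v|)^3\big).
\]
This is positive for all small $\varepsilon>0$ and all $v$ in a fixed small interval. Since $z(\zeta_0)$ is the only minimum point of $\Phi(x_0,y_0,\cdot)$, the midpoint $z(x_0,p)$ is, for small $\varepsilon$, the only minimum point of $\Phi(x_0,\exp_{x_0}p,\cdot)$, and it is nondegenerate. Hence $(x_0,p)\in\I$.

By \eqref{wmtw}, the function $r\mapsto(1-A(x_0,p))(p_0,p_0)$ is therefore convex on $[-R,R]$. As $(1-A)p=0$, it equals $\varepsilon^2r^2(1-A)(\eta,\eta)$. Now $1-A=S^{-1}+1-\Lambda$. By Cramer's rule, $\sigma S^{-1}(\eta,\eta)$ has a positive limit at $\zeta_0$. Letting $\varepsilon\to0$, and then $R\to\infty$, we find that
\[
r\longmapsto\frac{r^2}{\beta+(3q-\mu/2)r^2}
\]
is convex on $\mathbf R$. But it is bounded and not constant, a contradiction.

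\emph{Step 4: the barrier.} The construction of $h_0$ is symmetric in $x$ and $y$, so Steps 2 and 3 apply also to $\bar h_0$ at $\iota(\zeta_0)$. Thus the fiber Hessian of each of $h_0,\bar h_0$ is negative on the kernel of its fiber differential. Fix a Riemannian metric on $TM$. For $B$ large and then $\varepsilon>0$ small, the function
\[
h=h_0-Bh_0^2+\varepsilon\dist(\cdot,\zeta_0)^2
\]
satisfies the hypotheses of Lemma~\ref{L:h}. Also $h(\zeta_0)=0$, and $h\ge\varepsilon\dist(\cdot,\zeta_0)^2$ on $\G$ near $\zeta_0$.

We have $\tr U\ge\tr S^{-1}$, which tends to infinity at $\zeta_0$. So there is a closed ball $\mathcal N$ about $\zeta_0$, of some radius $r_0$, on which $(L-\partial_t)h<0$ along every solution. We may take $\mathcal N$ disjoint from the graphs at $t=0$, which lie in a compact subset of $\I$. Suppose that the minimum of $h$ on the part of a graph in $\mathcal N$ were less than $\varepsilon r_0^2$. It would be attained in the interior of $\mathcal N$ at a positive time, and there $(L-\partial_t)h\ge0$. So no graph meets $\mathcal N\cap\{h<\varepsilon r_0^2\}$.
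\end{proof}

\begin{proposition}\label{P:graph}
If there is no exceptional vector, then \eqref{R} holds on the graphs of all solutions with a single constant $C$.
\end{proposition}

\begin{proof}
Every $\zeta_0\in\G$ is covered by one of Lemmas~\ref{L:key}, \ref{L:two} and \ref{L:barrier}. So it has a neighborhood on which \eqref{R} holds, or one that no graph meets. Finitely many of these neighborhoods cover $\G$.
\end{proof}

\subsection{Second derivative estimates}

From now on we assume the conclusion of Proposition~\ref{P:graph}. All derivatives of $S$ and $f$ are bounded on $\G$, so none of the constants below depends on the distance to the cut locus. Let $\tilde u$ be $u$ minus its mean value on $M$. Then $\tilde u$ and $\tilde u_t$ are bounded.

\begin{lemma}\label{L:aux}
There are $c_2,C>0$ such that
\[
(L-\partial_t)(-\tilde u)\ge c_2\T-C,\qquad(L-\partial_t)\tfrac12|\nabla u|^2\ge\tr U-C\T .
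\]
\end{lemma}

\begin{proof}
By \eqref{L} and \eqref{dS},
\begin{align*}
Lu&=\tr\big((Q+QP^{-1}Q)(U-\Lambda)\big)+\tr\big(P^{-1}(\Lambda S^2-S-NN^T)\big)+p\cdot\partial_pf\\
&=\Lambda\tr S-\tr(P^{-1}NN^T)+p\cdot\partial_pf ,
\end{align*}
where we used $S=P+Q$. Since $NN^T\ge c_2>0$, the first inequality follows.

Differentiating \eqref{regular} once and commuting covariant derivatives gives $(L-\partial_t)\nabla u=O(\T)$. Therefore
\[
(L-\partial_t)\tfrac12|\nabla u|^2=\tr\big(w^{-1}(U-\Lambda)^2\big)+O(\T).
\]
Finally $\tr(w^{-1}U^2)=\tr U+\T$ and $\tr(w^{-1}U)\le2\T$.
\end{proof}

\begin{lemma}\label{L:U}
At a given point, let $\lambda$ be the largest eigenvalue of $U$ and $e_1$ a unit eigenvector for it. Extend $e_1$ by radial parallel transport, and put $U_{11}=U(e_1,e_1)$ and $V=(\nabla_1U)e_1$. Then at this point
\[
(L-\partial_t)U_{11}\ge\lambda^{-1}|V|^2_{w^{-1}}-C\lambda(\lambda+\T).
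\]
\end{lemma}

\begin{proof}
Let $Y=Q(\nabla_1U)Q$ and $Z=\nabla_1P=\nabla_1S+Y$, where $\nabla_1S$ is the covariant derivative of $S(x,\nabla u)$. Since $\nabla_{11}Q=-Q(\nabla_{11}U)Q+2YUY$, differentiating \eqref{regular} twice gives
\[
\partial_tU_{11}=w^{ij}\nabla_{11}U_{ij}+\tr(P^{-1}\nabla_{11}S)+\nabla_{11}f-\mathcal E ,
\]
where
\[
\mathcal E=\tr(P^{-1}ZP^{-1}Z)+2\tr(P^{-1}YUY)+\tr(YUYU).
\]
We have $(\nabla^2u)e_1=(\lambda-\Lambda)e_1$ and $\lambda\ge1$. Commuting derivatives,
\begin{gather*}
\nabla_{11}U_{ij}=\nabla_{ij}U_{11}+O(\lambda),\qquad\nabla_{11}f=(\partial_{p_k}f)\nabla_kU_{11}+O(\lambda^2),\\
\nabla_{11}S=(\partial_{p_k}S)\nabla_kU_{11}+\lambda^2\partial_{p_1}^2S+O(\lambda).
\end{gather*}
Hence
\begin{equation}\label{LU}
(L-\partial_t)U_{11}\ge\mathcal E-\lambda^2\tr(P^{-1}\partial_{p_1}^2S)-C\lambda(\lambda+\T).
\end{equation}

Let $a_1,\dots,a_n$ be an orthonormal eigenbasis of $P$, with eigenvalues $\pi_i$. Since $e_1$ is an eigenvector of $Q$,
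\[
S(a_i,e_1)=(\pi_i+\lambda^{-1})\langle a_i,e_1\rangle .
\]
So \eqref{R} applies with $a=a_i$, $b=e_1$ and $\delta=\pi_i+2\lambda^{-1}$. Write
\[
\lambda\,\partial_{p_1}S=Z-Y+O(1),\qquad S+\delta=(P+\pi_i)+(Q+\lambda^{-1})+\lambda^{-1}.
\]
Then \eqref{R} and \eqref{CS} give
\begin{equation}\label{each}
\lambda^2(\partial_{p_1}^2S)(a_i,a_i)\le2|Za_i|^2_{(P+\pi_i)^{-1}}+2|Ya_i|^2_{(Q+\lambda^{-1})^{-1}}+C(\lambda+\lambda^2\pi_i).
\end{equation}
We divide by $\pi_i$ and sum over $i$. By the symmetry of $Z$, the first terms contribute
\[
\sum_{i,j}\frac{2Z(a_i,a_j)^2}{\pi_i(\pi_i+\pi_j)}=\sum_{i,j}\frac{Z(a_i,a_j)^2}{\pi_i\pi_j}=\tr(P^{-1}ZP^{-1}Z).
\]
For the second terms we use $(Q+\lambda^{-1})^{-1}\le U-\frac\lambda2e_1\otimes e_1$. They contribute at most $2\tr(P^{-1}YUY)-\lambda|Ye_1|^2_{P^{-1}}$. The last terms contribute at most $C\lambda(\lambda+\T)$. Also $\tr(YUYU)\ge\lambda|Ye_1|^2_U$. Inserting these bounds in \eqref{LU},
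\[
(L-\partial_t)U_{11}\ge\lambda|Ye_1|^2_{P^{-1}+U}-C\lambda(\lambda+\T).
\]
Since $Ye_1=\lambda^{-1}QV$ and $Q(P^{-1}+U)Q=w^{-1}$, this is the assertion.
\end{proof}

\begin{theorem}\label{T:C2}
Every solution satisfies $|\nabla^2u|\le C$.
\end{theorem}

\begin{proof}
Let $\varphi=\frac B2|\nabla u|^2-B'\tilde u$, with constants $B,B'\ge1$ to be chosen. Maximize $\ln U(e,e)+\varphi$ over unit vectors $e$ and $0\le t\le t_1$. Since $U>0$ and $\varphi$ is bounded, it suffices to bound $\lambda$ at the maximum point. We may assume that there $t>0$ and $\lambda\ge B+B'$. Below, $C$, $C_1$ and $C_2$ do not depend on $B$ or $B'$.

In the notation of Lemma~\ref{L:U}, we have $\nabla U_{11}=-\lambda\nabla\varphi$ and $V=\nabla U_{11}+O(1)$. Moreover $\nabla\varphi=(BU-B\Lambda-B')\nabla u$ and $Uw^{-1}U=U+P^{-1}$. Hence $|\nabla\varphi|^2_{w^{-1}}\le C(B+B')^2(\lambda+\T)$, and
\[
\frac{|V|^2_{w^{-1}}-|\nabla U_{11}|^2_{w^{-1}}}{\lambda^2}\ge-\frac C\lambda\,\T^{1/2}\,|\nabla\varphi|_{w^{-1}}\ge-C(\lambda+\T).
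\]
Lemma~\ref{L:U} now gives $(L-\partial_t)\ln U_{11}\ge-C(\lambda+\T)$. Together with Lemma~\ref{L:aux},
\[
0\ge(L-\partial_t)(\ln U_{11}+\varphi)\ge-C_1(\lambda+\T)+B(\lambda-C_1\T)+B'(c_2\T-C_2).
\]
Take $B=C_1+1$ and $B'=1+C_1(1+B)/c_2$. Then $\lambda\le B'C_2$.
\end{proof}

\begin{corollary}[Staying away along the flow]\label{C:away}
The graphs of all solutions lie in one compact subset of $\I$, and $C^{-1}\le w\le C$.
\end{corollary}

\begin{proof}
Let $(x_j,\nabla u_j(x_j))\to(x,p)\in\G$, where the $u_j$ are time slices of solutions. Since $S\ge Q\ge C^{-1}$ on the graphs, $p$ is not conjugate. By Theorem~\ref{T:C2} we may assume, after subtracting constants, that $u_j\to u$ in $C^1$. By \eqref{support}, $u+c(\cdot,\exp_xp)$ is minimal at $x$. So every minimizing velocity from $x$ to $\exp_xp$ equals $\nabla u(x)$. Thus $(x,p)\in\I$. Finally $w\le U\le C$, while $\det w=e^{\theta-f}/\det S\ge C^{-1}$.
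\end{proof}

\section{Proof of Theorem~\ref{main}: Existence and uniform bounds}\label{S:long}

In this section and the next we assume (i), and that there is no exceptional vector.

\subsection*{Uniqueness}
Let $u,v$ be admissible solutions, continuous up to $t=0$, and let $\varepsilon>0$. At a spatial maximum of $u-v$ at a positive time, $\nabla u=\nabla v$ and $\nabla^2u\le\nabla^2v$, so $u_t\le v_t$. Therefore $u-v-\varepsilon t$ attains its maximum over $M\times[0,t_1]$ at $t=0$. Letting $\varepsilon\to0$ and exchanging $u$ and $v$, we get
\begin{equation}\label{comp}
\sup_M|u-v|(\cdot,t)\le\sup_M|u-v|(\cdot,0).
\end{equation}

\subsection*{Long time existence and uniform bounds}
For each smooth initial function in the sequence of Section~\ref{S:est}, the equation is strictly parabolic, so a solution exists for a short time. By Theorem~\ref{T:C2} and Corollary~\ref{C:away}, $(x,\nabla u,\nabla^2u)$ stays in a compact set on which \eqref{flow} is smooth, uniformly parabolic, and concave in $\nabla^2u$. The parabolic Evans--Krylov theorem and the Schauder estimates \cite[Chapters IV and XIV]{Li} then bound all derivatives of $u$ of positive order for $t\ge t_0>0$, by constants depending on $t_0$ and the order. Hence these solutions exist for all time.

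By \eqref{comp} they converge uniformly on $M\times[0,\infty)$ as their initial values tend to $u_0$. The estimates are uniform along the sequence. So the limit is a solution with initial value $u_0$ that is smooth and admissible for $t>0$ and obeys the same estimates.

\section{Proof of Theorem~\ref{main}: Exponential convergence}\label{S:conv}

This step follows \cite{KSW}, with the Krylov--Safonov Harnack inequality \cite[Chapter VII]{Li} in place of their Li--Yau estimate. For $t\ge1$ the equation $\theta_t=L\theta$ is uniformly parabolic with bounded coefficients. Apply the Harnack inequality on $M\times[t,t+1]$ to the nonnegative solutions $\sup\theta(\cdot,t)-\theta$ and $\theta-\inf\theta(\cdot,t)$, and add the results. This gives $\vartheta<1$, independent of $t$, such that
\[
\osc\theta(\cdot,t+1)\le\vartheta\osc\theta(\cdot,t).
\]
Both $\rho$ and $e^\theta\rho$ are probability densities, so $\theta(\cdot,t)$ vanishes somewhere. Hence $\sup|\theta(\cdot,t)|$ decays exponentially. By interpolation with the bounds of Section~\ref{S:long}, so does every $C^m$ norm of $u_t=\theta$. Thus $u(\cdot,t)$ converges exponentially in every $C^m$ to a function $u_\infty$. This function is admissible by Corollary~\ref{C:away} and has $\theta=0$. By Lemma~\ref{L:global}, $\exp\nabla u_\infty$ is the optimal map from $\rho$ to $\bar\rho$. This proves (i)$\Rightarrow$(ii).

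\section{Proof of Theorem~\ref{main}: Necessity}\label{S:nec}

The argument is Loeper's \cite{Lo}. Assume (ii). Starting from $u_0\equiv0$, we see that every pair of smooth positive densities has a smooth admissible optimal potential.

Fix $(x,p)\in\I$ and $\xi\perp\eta$, with $\eta\neq0$. For small $s$ put $y_s=\exp_x(p+s\eta)$ and $\psi_s=c(x,y_s)-c(\cdot,y_s)$. Fix a small $s>0$ and let $\psi=\max\{\psi_s,\psi_{-s}\}$. This function is $c$-convex. So it is the optimal potential from normalized volume to the image of that measure under $\exp\nabla\psi$. Approximate the image measure weakly by smooth positive densities, and let $u_j$ be the corresponding admissible potentials, with $u_j(x)=0$. They are uniformly Lipschitz. By Kantorovich duality, every uniform limit is an optimal potential for the limiting problem. Such a potential is unique up to a constant \cite{Mc}, so $u_j\to\psi$ uniformly.

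The function $\frac12(\psi_s+\psi_{-s})$ touches $\psi$ from below at $x$ and has gradient $p$ there. By $(*)$ and \eqref{support}, we get $\psi\ge\psi_0$. Therefore
\[
F=\tfrac12(\psi_s+\psi_{-s})-\psi_0\ge0\qquad\text{on }\{\psi_s=\psi_{-s}\}.
\]
Near $x$ this set is a smooth hypersurface, and $\xi$ is tangent to it. Since $F(x)=0$ and $\nabla F(x)=0$, it follows that $\nabla^2F(\xi,\xi)\ge0$. That is,
\[
A(x,p)(\xi,\xi)\ge\tfrac12\big(A(x,p+s\eta)+A(x,p-s\eta)\big)(\xi,\xi).
\]
Dividing the difference by $s^2$ and letting $s\to0$ gives $\Sm(\xi,\eta)\ge0$. This completes the proof of Theorem~\ref{main}.\qed

\end{document}
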